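\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\def\zz{{\mathbb{Z}}}
\def\rr{{\mathbb{R}}}
\def\cp{{\mathbb{CP}^2}}
\def\cpb{{\overline{\mathbb{CP}}{}^2}}
\def\rp{{\mathbb{RP}}}
\def\lie{{\mathfrak{g}}}
\def\mm{{\mathcal{M}}}
\def\del{{\partial}}
\def\eps{{\epsilon}}
\def\id{{\mathrm{id}}}
\def\hol{{\mathrm{hol}}}
\def\diff{{\mathrm{Diff}}}
\def\bs{{\,\natural\,}}

\begin{document}

\title[Exotic diffeomorphisms and connected sums]{Exotic diffeomorphisms that survive a prescribed connected sum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An exotic diffeomorphism of a simply connected four-manifold becomes smoothly trivial after enough stabilizations, and the known lower bounds on their number depend on a spin structure. We prove that for every closed oriented four-manifold $Z$, spin or not, some compact simply connected non-spin four-manifold with boundary has an exotic diffeomorphism which survives connected sum with $Z$. In particular, no fixed number of twisted stabilizations is enough. The proof counts solutions of small energy to a perturbed anti-self-duality equation.
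\end{abstract}

\maketitle

\section{Introduction}

In \cite{Ru}, Ruberman found the first exotic diffeomorphisms of four-manifolds: they are isotopic to the identity through homeomorphisms, but not through diffeomorphisms. On a simply connected manifold such a map becomes smoothly isotopic to the identity after sufficiently many stabilizations, that is, connected sums with $S^2\times S^2$. This is due to Quinn \cite{Q, GGHKP} for closed manifolds, and to Saeki \cite{Sa} and Orson and Powell \cite{OP} for manifolds with boundary. Auckly, Kim, Melvin and Ruberman \cite{AKMR} showed that one stabilization suffices for examples of Ruberman's type. This leads to the question of whether one stabilization, or at least a fixed number, is always enough.

The progress so far concerns spin manifolds. Lin \cite{Li} proved that the exotic Dehn twist on $K3\#K3$ of \cite{KM} survives one stabilization. Kang, Park and Taniguchi \cite{KPT} gave an exotic diffeomorphism of a contractible manifold which survives two. Both proofs use the $Pin(2)$ symmetry of the Seiberg-Witten equations, so they apply neither to non-spin manifolds nor to the twisted stabilization by $\cp\#\cpb$. Exotic diffeomorphisms are also known to survive sums with certain manifolds that have nontrivial Bauer-Furuta invariants \cite{Ba}. To our knowledge, however, no exotic diffeomorphism of a simply connected manifold has been shown to survive one twisted stabilization, and none of a non-spin simply connected manifold has been shown to survive one ordinary stabilization.

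In this paper we show that, for manifolds with boundary, no choice of summand works for all diffeomorphisms. If $f:W\to W$ is the identity on a collar of $\del W$, we form $W\#Z$ inside that collar and write $f\#\id$ for the extension of $f$. We denote by $d(Z)$ the least number of generators of $\pi_1(Z)$.

\begin{theorem}
\label{main}
For every $n\geq 0$ there exist a compact, simply connected, oriented, non-spin smooth four-manifold $W$, bounded by a homology sphere, and a diffeomorphism $f:W\to W$, equal to the identity near $\del W$, with the following properties:
\begin{enumerate}
\item $f$ is topologically isotopic to the identity relative to $\del W$;
\item if $Z$ is any closed, connected, oriented smooth four-manifold with $b_2^+(Z)+d(Z)\leq n$, then $f\#\id$ is not smoothly isotopic to the identity of $W\#Z$, even by an isotopy that moves the boundary.
\end{enumerate}
\end{theorem}

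Every closed, connected, oriented $Z$ is covered by some $n$, and there is no condition on $b_2^-(Z)$. For example, the same $f$ survives the sum with $n\cp\#\,l\,\cpb$ for all $l$.

\begin{corollary}
There is no bound on the number of stabilizations, ordinary or twisted, needed to trivialize exotic diffeomorphisms of compact simply connected non-spin four-manifolds.
\end{corollary}

When $Z$ is simply connected, the diffeomorphism also survives in the abelianization of the mapping class group:

\begin{theorem}
\label{abel}
For $W$ and $f$ as above, and $Z$ closed and simply connected with $b_2^+(Z)\leq n$, the class of $f\#\id$ in $H_1(\pi_0\diff(W\#Z,\del);\zz/2)$ is nonzero.
\end{theorem}

The boundary is essential to the argument, and we prove nothing about diffeomorphisms of closed manifolds.

The idea of the proof is that a 2-handle with a large framing $N$ hardly restricts the holonomy of a connection of energy $O(1/N)$. Hence a simply connected manifold built from such handles retains information about the $SO(3)$ representations of the group that was killed. We use a group whose relations force one of two sets of generators to be trivial. The two alternatives correspond to two fillings $V^+$ and $V^-$ of one homology sphere. Our $W$ contains two copies of $V^+$, and $f$ changes them to $V^-$ and back in alternating order. We show that the holonomies of the solutions to a perturbed anti-self-duality equation must follow this cycle of four states. Summing with $Z$ multiplies the count of solutions by a power of $w_3\in H^3(BSO(3);\zz/2)$, and this class is not nilpotent.

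Several ingredients come from earlier work. Auckly and Ruberman \cite{AuR} use commutators to build exotic families of diffeomorphisms. Compactness from small energy is used as in Fintushel and Stern \cite{FS}, and perturbations defined by parallel transport go back to Donaldson \cite{Do}. The class $w_3$ underlies Fr\o yshov's invariant $q_3$, which Daemi, Liu and Miller Eismeier \cite{DLM} apply to indefinite four-manifolds. For the parallel problem about corks, see \cite{Ka} and \cite{ADMT}.

\section{The setup}

Throughout the paper we fix
$$ k=n+2, \qquad m=4k-1=3k+1+n. $$
The construction also depends on a large odd integer $N$, which will be chosen in terms of $k$ alone.

We need the following facts about compact, simply connected, oriented smooth four-manifolds $V$ and $V'$ with the same boundary, an integral homology sphere.

\begin{enumerate}
\item[(a)] If $V$ and $V'$ have isomorphic intersection forms, the identity of the boundary extends to a homeomorphism $V\to V'$ \cite{Fr, Bo}.
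\item[(b)] If $V$ is not spin, surgery on a framed circle in $V$ yields a manifold diffeomorphic to $V\#(S^2\times S^2)$ relative to the boundary \cite{Wa}, \cite[\S 5.2]{GS}.
\item[(c)] If $V$ is indefinite, every automorphism of the intersection form of $V\#(S^2\times S^2)$ is induced by a diffeomorphism fixing the boundary \cite[Theorem 2]{Wa}. (See also \cite{MS} for this relative form.)
\item[(d)] A homeomorphism of $V$ that fixes the boundary and acts trivially on $H_2(V)$ is topologically isotopic to the identity relative to the boundary \cite{OP}.
\end{enumerate}

\subsection{Two fillings of a homology sphere.}
Consider the presentation with generators
$$ x_1,\dots,x_k,\quad y_1,\dots,y_k,\quad a_0,\dots,a_{2m}$$
and relators
\begin{equation}
\label{rel}
[\,a_l x_i a_l^{-1},\, y_j\,] \qquad \text{for all } l,i,j.
\end{equation}
The relators become trivial words if we delete all the $x_i$, or all the $y_j$.

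Let $O\subset S^3$ be an unlink with one component $O_g$ for each generator $g$, drawn as the closure of a trivial braid in a box $D^2\times[0,1]$. Give each relator $w$ its own horizontal slab of the box. In that slab draw a strand which, as it rises, traces the loop $w$ in the punctured disc, and close it by a vertical arc just outside the box. This is a knot $J_w$ representing $w$ in $\pi_1(S^3\setminus O)$. Let $J$ be the union of the $J_w$. All linking numbers in $O\cup J$ vanish.

If we erase all the $O_{y_j}$, each loop $w$ becomes null-homotopic in the punctured disc, so each strand can be straightened within its slab. Therefore $O\cup J$ becomes an unlink. The same happens if we erase all the $O_{x_i}$.

Give $O\cup J$ the zero framing. Add a meridian $\mu_g$ of each $O_g$ with framing $-N$, and a meridian $\mu_w$ of each $J_w$ with framing $-1$. The linking matrix is unimodular, so surgery on this link is a homology sphere $M$.

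Define $V^+$ by putting dots on all the components of $O\cup J$ except the $O_{y_j}$, and attaching 2-handles along the remaining circles. Define $V^-$ in the same way, with the $O_{x_i}$ in place of the $O_{y_j}$. Both manifolds have boundary $M$. Each dotted circle is cancelled by its meridian, so both are simply connected. Their intersection forms are sums of $k$ copies of
$\left(\begin{smallmatrix}0&1\\1&-N\end{smallmatrix}\right)$.
Hence they are odd, with $b_2^+=b_2^-=k$. By (a) there is a homeomorphism $h:V^+\to V^-$ which is the identity on $M$.

Let $S$ be the connected sum of $k+1$ copies of $S^2\times S^2$, with an open ball removed.

\begin{lemma}
\label{phi}
There is a diffeomorphism $\varphi:V^+\bs S\to V^-\bs S$, equal to the identity near the boundary, which is topologically isotopic to $h\bs\id$ relative to the boundary.
\end{lemma}

\begin{proof}
Put dots only on $J$ and on the $O_{a_l}$. The resulting manifold is obtained from each of $V^{\pm}$ by surgery on $k$ circles. By (b), the manifolds $V^\pm\#k(S^2\times S^2)$ are diffeomorphic relative to the boundary. After one more stabilization, (c) lets us arrange that the diffeomorphism induces $h_*\oplus\id$ on $H_2$. Now apply (d).
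\end{proof}

\subsection{The diffeomorphism.}
\label{sec:f}
For signs $t_1,t_2$ set
$$ W^{t_1t_2}=V^{t_1}\bs S\bs V^{t_2}.$$
These four manifolds have boundary $M\#M$ and $b_2^+=3k+1$. Let $\varphi_1$ be $\varphi$ applied to the first two summands, and let $\varphi_2$ be $\varphi$ applied to the last two, in each case extended by the identity. We define $f$ to be the composition
\begin{equation}
\label{square}
W^{++}\xrightarrow{\ \varphi_1\ } W^{-+}\xrightarrow{\ \varphi_2\ } W^{--}\xrightarrow{\ \varphi_1^{-1}\ } W^{+-}\xrightarrow{\ \varphi_2^{-1}\ } W^{++}.
\end{equation}
By Lemma~\ref{phi}, $\varphi_1$ and $\varphi_2$ are topologically isotopic to copies of $h$ acting on the two outer summands. These commute, so $f$ is topologically isotopic to the identity relative to the boundary. The manifold $W$ of Theorem~\ref{main} will be $W^{++}$ with a homology cobordism attached.

\subsection{The cap.}
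\label{sec:cap}
Blowing down the $\mu_w$ changes the framings on $J$ to $+1$. Thus $M$ also bounds the handlebody with dots on all of $O$, with $(+1)$-framed 2-handles along $J$, and with $(-N)$-framed 2-handles along the $\mu_g$. Let $H$ be this handlebody with the opposite orientation. It is simply connected and negative definite. The {\bf cap} is
$$K=H\bs H, \qquad \del K=-(M\#M).$$

Let $\Gamma$ be the set of generators $x_i^\nu, y_j^\nu, a_l^\nu$ of the two copies, $\nu=1,2$. Let $U\subset K$ be the union of all the handles except those attached along the $\mu_g$, $g\in\Gamma$. The manifold $U$ does not depend on $N$. We represent each $g\in\Gamma$ by a loop in the interior of $U$, based at a point $p$. Both copies of the relators (\ref{rel}) are null-homotopic in $U$. In the orientation of $K$, the remaining handles have framing $+N$. We call them the {\bf long handles}.

A second meridian of $O_{y_j}$, parallel to $\mu_{y_j}$, bounds a cocore disc in $V^+$. A neighborhood of this disc is a 0-framed 2-handle attached to $U$. Let $U^{\nu,+}$ be the union of $U$ with these $k$ handles in the $\nu$th copy of $V^+$. Define $U^{\nu,-}$ similarly, using $V^-$ and the $x_i$. Then:

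\begin{itemize}
\item the manifolds $U^{\nu,\pm}$ do not depend on $N$;
\item $W^{t_1t_2}\cup K$ contains both $U^{1,t_1}$ and $U^{2,t_2}$;
\item the $y_j^\nu$ are null-homotopic in $U^{\nu,+}$, and the $x_i^\nu$ are null-homotopic in $U^{\nu,-}$.
\end{itemize}

\subsection{The geometry of the long handles.}
Take the oriented unit disc bundle of Euler number $1$ over the torus $\rr^2/\zz^2$, with coordinates $(s,\theta)$ on the base. Trivialize it near the two circles $s=0$ and $\theta=0$, and let $z$ be the fiber coordinate there. Choose a metric on the total space which is a product over a neighborhood of these circles. Choose also a closed Thom form $\sigma$, supported in the subbundle of radius $1/2$, which over that neighborhood is the pullback of a fixed 2-form $\omega$ on the fiber. Set
$$\kappa_{\pm}=\|\sigma^\pm\|^2_{L^2}.$$
The sign of the framing enters the proof through the identity
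\begin{equation}
\label{kappa}
\kappa_+-\kappa_-=\int\sigma\wedge\sigma=1.
\end{equation}

Pull these data back to the cylinder $[0,N]\times\rr/\zz$, and close the end $s=N$ with a copy of $D^2\times D^2$ carrying a fixed product metric. The result is a disc bundle over a disc, with Euler number $N$ relative to the trivialization at $s=0$. If we attach it to $U$ by matching that trivialization with the zero framing of $\mu_g$, we obtain a 2-handle with framing $N$. This is our model for each long handle.

Fix a metric on $U$, independent of $N$, which continues the product metric near the attaching regions. Extend it to fixed metrics on the $U^{\nu,\pm}$. We now have a metric on $K$. If $X$ is a closed, connected, oriented four-manifold containing $K$, a metric on $X$ is called {\bf admissible} if it restricts to this one. Nothing is assumed about it outside $K$.

For $0\leq j<N$, the {\bf block} $B_j$ of a long handle is the subbundle of radius $1/2$ over the square $[j,j+1]\times[0,1]$. We view it as a ball whose faces $\theta=0$ and $\theta=1$ are identified in $K$. The blocks have slightly larger neighborhoods $\hat B_j$ which are mutually isometric balls, immersed in $K$, and which cover each point at most four times. We write $q_j$ for the point $(s,\theta,z)=(j,0,0)$. We fix a smooth contraction of $B_0$ to $q_0$, and translate it to the other blocks.

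\subsection{The equation.}
Let $X\supset K$ have an admissible metric, and let $A$ be an $L^6_1$ connection on the trivial $SO(3)$ bundle over $X$. Such a connection is continuous, so it has holonomies $\hol_g(A)\in SO(3)$ for $g\in\Gamma$. We identify $\lie=\mathfrak{so}(3)$ with $\rr^3$, so that $\exp(v)$ is the rotation about $v$ by the angle $|v|$. For matrices we use the operator norm.

Let $\xi=(\xi_g)\in\lie^\Gamma$, and regard each $\xi_g$ as a vector in the adjoint bundle at $p$. Parallel transport it along a fixed path in $U$ to the point $q_0$ of the $g$th long handle, then along the line $\theta=z=0$ to $q_j$, and then over $B_j$ along the paths of the contraction. This gives a bounded section $\xi_g^A$ over the blocks, of constant length $|\xi_g|$. It may jump across the faces of the blocks. Let $\Xi(A,\xi)$ be the $\lie$-valued 2-form which equals $\sigma\otimes\xi_g^A$ on the blocks of the $g$th long handle, for each $g$, and vanishes elsewhere. We consider the equation
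\begin{equation}
\label{asd}
F_A^+=\frac1N\,\Xi(A,\xi)^+,
\end{equation}
in which both $A$ and $\xi$ are unknowns.

The equation is invariant under the $L^6_2$ gauge group $\mathcal G$, which acts on $\xi$ through evaluation at $p$. Parallel transport depends smoothly on $A\in C^0$, and $L^6_1\subset C^0$ is compact. Hence the right hand side is a smooth map to $L^6$ with compact derivative.

Since the bundle is trivial, $\|F_A^-\|_{L^2}=\|F_A^+\|_{L^2}$. For a solution of (\ref{asd}) we get
\begin{equation}
\label{energy}
\|F_A^\pm\|^2_{L^2(X)}=\frac{\kappa_+|\xi|^2}{N},\qquad \|F_A^+\|_{L^\infty}\leq \frac{C|\xi|}{N}.
\end{equation}

\section{Compactness}

The main point is to bound $\xi$ in terms of the holonomy, uniformly in the manifold $X$ and its metric.

\begin{proposition}
\label{apriori}
There are constants $r\in(0,1]$, $C_0$ and $N_0$, depending only on $k$, with the following property. If $N\geq N_0$, then for any $X\supset K$ and any admissible metric, every solution of (\ref{asd}) with $|\xi|\leq r$ satisfies
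$$ |\xi|\leq C_0\max_{g\in\Gamma}|\hol_g(A)-1|.$$
\end{proposition}

We begin with a standard local estimate. For a connection over a region $R$, write
$$\eps(A;R)=\|F_A\|_{L^2(R)}+\|F_A^+\|_{L^\infty(R)}.$$

\begin{lemma}
\label{gauge}
Let $\hat B$ be a closed 4-ball with a Riemannian metric, and let $B$ be a compact subset of its interior. If $\eps(A;\hat B)$ is small enough, there is a gauge near $B$ in which the connection form $a$ satisfies
$$\|a\|_{C^0(B)}+\|a\|_{L^6_1(B)}\leq C\eps(A;\hat B).$$
The constants depend only on $\hat B$, $B$ and the metric.
\end{lemma}

\begin{proof}
Uhlenbeck's theorem \cite{U} gives a gauge with $a\in L^3_1$, $d^*a=0$ and $\|a\|_{L^2_1}\leq C\|F_A\|_{L^2}$, where $d^*$ is taken in a Euclidean metric on $\hat B$. The operator $d^*\oplus d^+$ is elliptic, and $d^+a=F_A^+-(a\wedge a)^+$. For a cutoff function $\chi$ we obtain
$$\|\chi a\|_{L^3_1}\leq C\bigl(\|F_A^+\|_{L^3}+\|a\|_{L^3}+\|a\|_{L^4}\|\chi a\|_{L^{12}}\bigr).$$
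Since $L^3_1\subset L^{12}$ and $\|a\|_{L^4}$ is small, the last term can be absorbed on the left. This bounds $a$ in $L^{12}$, and hence $a\wedge a$ in $L^6$, on a smaller ball. A second elliptic estimate gives the $L^6_1$ bound, and $L^6_1\subset C^0$.
\end{proof}

Suppose we fix a compact Riemannian four-manifold $R$ and a compact smooth family of homotopies of loops in its interior. Subdivide the homotopies into small squares and apply Lemma~\ref{gauge} to each square. We find that, when $\eps(A;R)$ is small, the holonomies at the two ends of each homotopy agree up to conjugation and an error of at most $C\eps(A;R)$. Together with (\ref{energy}), this gives:

\begin{lemma}
\label{hol}
There is a constant $C$, depending only on $k$, such that the following hold for all large $N$ and every solution of (\ref{asd}) with $|\xi|\leq1$.
\begin{enumerate}
\item Each relator (\ref{rel}), in either copy, evaluated on the $\hol_g(A)$, lies within $C/\sqrt N$ of $1$.
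\item If the inclusion of $U$ extends to an isometric embedding of $U^{\nu,+}$ in $X$, then $|\hol_{y_j^\nu}(A)-1|\leq C/\sqrt N$ for all $j$. The same holds for $U^{\nu,-}$ and the $x_i^\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{apriori}]
In this proof all constants depend only on $k$. We assume that $|\xi|\leq1$ and that $N$ is large, and we estimate
$$I=\int_X\langle\,\Xi\wedge F_A\rangle=\langle\Xi^+,F_A^+\rangle_{L^2}-\langle\Xi^-,F_A^-\rangle_{L^2}$$
in two ways. We have $\|\Xi^\pm\|_{L^2}^2=N\kappa_\pm|\xi|^2$. By (\ref{asd}), (\ref{energy}) and the Cauchy-Schwarz inequality,
\begin{equation}
\label{lower}
I\geq c\,|\xi|^2,\qquad c=\kappa_+-\sqrt{\kappa_+\kappa_-}.
\end{equation}
By (\ref{kappa}), $c>0$.

For the upper bound, consider the contribution $I_g$ of one long handle. Put $\eps_j=\eps(A;\hat B_j)$ and $E=\sum_j\eps_j$. By (\ref{energy}), each $\eps_j$ is small, and
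\begin{equation}
\label{E}
E\leq 2\sqrt N\,\|F_A\|_{L^2(X)}+N\|F_A^+\|_{L^\infty}\leq C|\xi|.
\end{equation}

Let $a_j$ be the connection form on $B_j$ given by Lemma~\ref{gauge}. After a constant gauge transformation, we may assume that the frame at $q_j$ is the transport of the frame at $p$ along the path used to define $\xi_g^A$. In this gauge we have $\xi_g^A=\xi_g+O(\eps_j|\xi|)$ and $F_A=da_j+O(\eps_j^2)$ on $B_j$. The form $\sigma$ is closed, and equals $\omega$ over the boundary of the square. Stokes' theorem therefore gives
\begin{equation}
\label{stokes}
\int_{B_j}\sigma\wedge\langle\xi_g^A,F_A\rangle=\int_{|z|\leq1/2}\langle\xi_g,b_j(z)\rangle\,\omega+O(\eps_j^2|\xi|),
\end{equation}
where $b_j(z)$ is the integral of $a_j$ around the loop
$$\ell_j(z)=\del\bigl([j,j+1]\times[0,1]\bigr)\times\{z\}.$$
In the same gauge, the holonomy around $\ell_j(z)$ is $1-b_j(z)+O(\eps_j^2)$.

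We now add these contributions. Fix $z$, transport the frame at $q_0$ radially to $(0,0,z)$, and then transport it along the line $s\mapsto(s,0,z)$. Let $c_j\in SO(3)$ be the holonomy around the circle $\{j\}\times\rr/\zz\times\{z\}$, written in this frame. The sides $\theta=0$ and $\theta=1$ of $\ell_j(z)$ both lie on our line. So in this frame the holonomy around $\ell_j(z)$ is $c_j^{-1}c_{j+1}$.

At the point $(j,0,z)$, this frame differs from that of the gauge $a_j$ by $O(E)$. Indeed, transport around each rectangle $[i,i+1]\times\{0\}\times[0,z]$ is $1+O(\eps_i)$, and radial transport from $q_j$ is $1+O(\eps_j)$ in the gauge $a_j$. Since $b_j(z)=O(\eps_j)$, it follows that
$$c_j^{-1}c_{j+1}=1-b_j(z)+O(E\eps_j).$$
For orthogonal matrices $u_j$, a telescoping sum shows that
$$\Bigl|\prod u_j-1-\sum(u_j-1)\Bigr|\leq\Bigl(\sum|u_j-1|\Bigr)^2.$$
Hence
\begin{equation}
\label{tele}
c_0^{-1}c_N=1-\sum_jb_j(z)+O(E^2).
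\end{equation}

The circle at $s=N$ bounds a disc in the end piece $D^2\times D^2$. The circle at $s=0$ is freely homotopic in $U$ to $g^{\pm1}$. These homotopies have neighborhoods whose geometry is independent of $N$. By the discussion before Lemma~\ref{hol},
$$|c_N-1|\leq \frac{C|\xi|}{\sqrt N},\qquad |c_0-1|\leq|\hol_g(A)-1|+\frac{C|\xi|}{\sqrt N}.$$
Combining this with (\ref{E}), (\ref{stokes}) and (\ref{tele}), we get
$$|I_g|\leq C|\xi|\Bigl(|\hol_g(A)-1|+\frac{|\xi|}{\sqrt N}+|\xi|^2\Bigr).$$
Summing over $g$ and comparing with (\ref{lower}) gives
$$|\xi|\leq C_1\Bigl(\max_g|\hol_g(A)-1|+\frac{|\xi|}{\sqrt N}+|\xi|^2\Bigr).$$
Choose $r$ and $N_0$ so that $C_1r\leq1/4$ and $C_1/\sqrt{N_0}\leq1/4$. The proposition then holds with $C_0=2C_1$.
\end{proof}

\begin{proposition}
\label{compact}
After increasing $N_0$, still in terms of $k$ alone, the following holds for $N\geq N_0$. For any $X\supset K$ and any compact smooth family of admissible metrics, the space of solutions of (\ref{asd}) with $|\xi|\leq r$ is compact modulo gauge.
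\end{proposition}

\begin{proof}
Take a sequence of solutions $(A_i,\xi_i)$ for convergent metrics. Cover $X$ by small balls which, after rescaling, are close to the Euclidean unit ball. Rescaling preserves the $L^2$ norm of the curvature and decreases the $L^\infty$ norm of $F^+$. By (\ref{energy}), the hypothesis of Lemma~\ref{gauge} holds on these balls once $N$ exceeds a bound that depends neither on $X$ nor on the metrics. Thus the curvatures are bounded in $L^6$.

By Uhlenbeck's weak compactness theorem \cite{U, We}, after changing gauge and passing to a subsequence, $A_i$ converges to some $A$ weakly in $L^6_1$, and hence in $C^0$. By the local slice theorem \cite{We} we can also arrange that $d_A^*(A_i-A)=0$. Passing to a further subsequence, $\xi_i\to\xi$. Then $\Xi(A_i,\xi_i)\to\Xi(A,\xi)$ uniformly, so $(A,\xi)$ is a solution. Subtracting the equations shows that $d_A^+(A_i-A)\to0$ in $L^6$. By the elliptic estimate, $A_i\to A$ in $L^6_1$.
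\end{proof}

\section{Counting solutions}

\subsection{Prescribing the holonomy.}
The set $\Gamma$ contains $4k=m+1$ generators of the form $x_i^\nu$ or $y_j^\nu$. We use them to index the coordinates of a point $\beta\in S^m$. Given $\beta$, a point $\alpha\in S^{2m}$ and an orthonormal pair $e_1,e_2\in\lie$, define $v\in\lie^\Gamma$ by
$$v_g=\alpha_l\,e_1\ \text{ for } g=a_l^\nu,\qquad v_g=\beta_g\,e_2\ \text{ for } g=x_i^\nu,\,y_j^\nu.$$
These vectors form a compact submanifold $P\subset\lie^\Gamma$, on which $SO(3)$ acts freely with quotient $\rp^{2m}\times\rp^m$. The associated bundle $\lie_P=P\times_{SO(3)}\lie$ is $L_1\oplus L_2\oplus(L_1\otimes L_2)$, where $L_1,L_2$ are the tautological line bundles. Writing $\tau_i=w_1(L_i)$ and using $\tau_2^{m+1}=0$, we have
\begin{equation}
\label{w3}
w_3(\lie_P)^m=\tau_1^m\tau_2^m(\tau_1+\tau_2)^m=\tau_1^{2m}\tau_2^m\neq0.
\end{equation}

Fix $\delta\in(0,1)$ with $C_0\delta<r$. Let $X\supset K$ be as before, and let $\gamma_1,\dots,\gamma_d$ be loops, based at some point of $X$, which generate $\pi_1(X)$. Assume that
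\begin{equation}
\label{index}
b_2^+(X)-b_1(X)+d=m.
\end{equation}
For $0\leq\delta'\leq\delta$, let $\mm_{\delta'}$ be the space of gauge equivalence classes of triples $(A,\xi,v)$, with $|\xi|<r$ and $v\in P$, that satisfy (\ref{asd}) and
\begin{equation}
\label{constraint}
\hol_g(A)=\exp(\delta'v_g)\ \ (g\in\Gamma),\qquad \hol_{\gamma_i}(A)=1\ \ (1\leq i\leq d).
\end{equation}
The gauge group acts on $v$ through evaluation at $p$. Since $SO(3)$ acts freely on $P$, the group $\mathcal G$ acts freely on triples, even when $A$ is reducible, and the quotient is a Banach manifold. Taking logarithms in (\ref{constraint}), we see that $\mm_{\delta'}$ is the zero set of a smooth Fredholm section over an open subset of this manifold. Its index is
$$3\bigl(b_1(X)-b_2^+(X)-d\bigr)+\dim P/SO(3)=0.$$
By Proposition~\ref{apriori}, solutions have $|\xi|\leq C_0\delta<r$. By Proposition~\ref{compact}, the zero set is compact, also when $\delta'$ and the metric vary in a compact family.

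We use the mod 2 Euler class of a Fredholm section in its standard form \cite{Sm, DK, Br}. If the zero set is compact, a small perturbation makes it a closed manifold, of dimension equal to the index, inside any prescribed neighborhood. A compact family of such sections gives a cobordism. If the index is zero and the zero set is a manifold whose tangent spaces are the kernels of the linearization, then the number of points after perturbation is, mod 2, the top Stiefel-Whitney number of the bundle of cokernels. We denote the mod 2 count by $\#\mm_{\delta'}$.

\begin{proposition}
\label{count}
For $N\geq N_0$ and every admissible metric, $\#\mm_\delta=1$.
\end{proposition}

\begin{proof}
By cobordism invariance it suffices to compute $\#\mm_0$. For $\delta'=0$, Proposition~\ref{apriori} gives $\xi=0$. Then $A$ is flat by (\ref{energy}), and its holonomy is trivial by (\ref{constraint}). Hence $\mm_0=P/SO(3)$.

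In the Coulomb slice at the product connection, the linearization in the directions normal to $\mm_0$ is $D\otimes\id_\lie$, where
\begin{gather*}
D:\ker d^*\oplus\rr^\Gamma\to L^6(\Lambda^+)\oplus\rr^\Gamma\oplus\rr^d,\\
D(a,\zeta)=\Bigl(d^+a-\frac1N\sum_g\zeta_g\sigma_g^+,\ -\int_ga,\ -\int_{\gamma_i}a\Bigr).
\end{gather*}
Here $a$ is a real 1-form, and $\sigma_g$ denotes $\sigma$ on the blocks of the $g$th long handle. By (\ref{index}), $D$ has index $-m$.

We claim that $D$ is injective. Suppose $D(a,\zeta)=0$, and let $e\in\lie$ be small and nonzero. The constant section $e$ is parallel for the abelian connection $a\otimes e$. Therefore $(a\otimes e,\zeta\otimes e)$ is an exact solution of (\ref{asd}), with $\hol_g=1$ for all $g$. Proposition~\ref{apriori} gives $\zeta=0$. Then $d^+a=0$, so $a$ is harmonic. Its periods vanish, so $a=0$.

The cokernel of $D$ thus has dimension $m$, and the bundle of cokernels over $\mm_0$ is the sum of $m$ copies of $\lie_P$. The result follows from (\ref{w3}).
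\end{proof}

\subsection{The position of the solutions.}
The count does not see the smooth structure. The information lies in the values of $v$ at which the solutions occur. Define $\lambda=(\lambda_1,\lambda_2):P/SO(3)\to\rr^2$ by
$$\lambda_\nu(v)=\sum_i|v_{x_i^\nu}|^2-\sum_j|v_{y_j^\nu}|^2.$$

\begin{proposition}
\label{position}
If $N$ is large enough in terms of $k$, then for any $X\supset K$ and any admissible metric, every point of $\mm_\delta$ satisfies:
\begin{enumerate}
\item $\max(|\lambda_1|,|\lambda_2|)>1/4$;
\item $\pm\lambda_\nu>-1/4$, whenever the inclusion of $U$ extends to an isometric embedding of $U^{\nu,\pm}$ in $X$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose first that the rotations $\exp(\delta v_g)$ satisfy both copies of the relations (\ref{rel}) exactly. Pick $l$ with $\alpha_l\neq0$. If $v_{x_i^\nu}$ and $v_{y_j^\nu}$ were both nonzero, the images of $a_l^\nu x_i^\nu(a_l^\nu)^{-1}$ and $y_j^\nu$ would be rotations about different axes, by angles in $(0,1)$. Such rotations do not commute. So for each $\nu$, either all the $v_{x_i^\nu}$ or all the $v_{y_j^\nu}$ vanish. It follows that $|\lambda_1|+|\lambda_2|=|\beta|^2=1$.

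Since $P$ is compact and $\delta$ is independent of $N$, statement (1) now follows from Lemma~\ref{hol}(1). Statement (2) follows from Lemma~\ref{hol}(2), which makes the negative terms of $\pm\lambda_\nu$ tend to zero as $N\to\infty$.
\end{proof}

From now on we fix an odd $N\geq N_0$ for which Proposition~\ref{position} holds. This choice is made before those of $\varphi$ and $Z$.

\subsection{A winding number.}
Consider the mapping torus of a diffeomorphism of $X$ which is the identity on $K$ and on the loops $\gamma_i$. Choose a smooth family of admissible metrics on its fibers. The spaces $\mm_\delta$ of the fibers fit together into the compact zero set of a section of index one. A small perturbation gives a closed 1-manifold $\mm$, on which the strict inequalities of Proposition~\ref{position} continue to hold. By Proposition~\ref{count}, the projection from $\mm$ to the base circle has odd degree.

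By Proposition~\ref{position}(1), $\lambda$ does not vanish on $\mm$. We define the {\bf winding number} of the mapping torus to be the mod 2 degree of
$$\lambda/|\lambda|:\mm\to S^1.$$
Admissible metrics form a convex set, and Proposition~\ref{position}(1) holds for all of them. Hence any two choices are related by a cobordism on which $\lambda\neq0$, and the winding number is independent of the metrics and the perturbation.

\section{Proofs of Theorems \ref{main} and \ref{abel}}

Let $Z$ be as in Theorem~\ref{main}, and set $d=d(Z)$. We first work on $W^{++}\#Z$, relative to the boundary. Any relation in its mapping class group persists after a further connected sum in a collar. We may therefore add copies of $\cp$ to $Z$ until
$$b_2^+(Z)-b_1(Z)+d=n.$$
Set
$$X^{t_1t_2}=(W^{t_1t_2}\#Z)\cup K.$$
Here the sum is taken in a ball that is fixed by $\varphi_1$ and $\varphi_2$ and is disjoint from the $U^{\nu,\pm}$. Choose loops $\gamma_1,\dots,\gamma_d$ in the summand $Z$ that generate its fundamental group. Since $K$ is simply connected and negative definite, they generate $\pi_1(X^{t_1t_2})$, and (\ref{index}) holds. Let $\hat f$ be the extension of $f$ to $X^{++}$ by the identity.

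\begin{proposition}
\label{one}
The mapping torus of $\hat f$ has winding number $1$.
\end{proposition}

\begin{proof}
Take the base circle to be the boundary of the square $[-1,1]^2$, with coordinates $t=(t_1,t_2)$. By (\ref{square}), the mapping torus is obtained by placing $X^{t_1t_2}$ over the four corners, and joining adjacent corners by the mapping cylinders of $\varphi_1$ and $\varphi_2$.

At each corner choose an admissible metric that restricts to the fixed metrics on $U^{1,t_1}$ and $U^{2,t_2}$. Along each side take convex combinations of the metrics at its ends, constant near the corners. The map $\varphi_1$ is the identity on $K$ and on the last summand $V^{t_2}$, while $\varphi_2$ is the identity on $K$ and on the first summand $V^{t_1}$. Therefore every fiber over the side $t_\nu=\pm1$ contains $U^{\nu,\pm}$ isometrically. By Proposition~\ref{position}(2), on $\mm$ we have
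\begin{equation}
\label{side}
t_\nu\lambda_\nu>-1/4\quad\text{whenever }|t_\nu|=1.
\end{equation}

Suppose that $\lambda=-ct$ at some point of $\mm$, with $c\geq0$. Then $c=\max(|\lambda_1|,|\lambda_2|)>1/4$. For an index $\nu$ with $|t_\nu|=1$ we get $t_\nu\lambda_\nu=-c<-1/4$, contradicting (\ref{side}). So the linear homotopy from $\lambda$ to the projection $t$ avoids the origin. The projection has odd degree, and hence so does $\lambda/|\lambda|$.
\end{proof}

\begin{proposition}
\label{relative}
The class of $f\#\id$ in $\pi_0\diff(W^{++}\#Z,\del)$ is nontrivial. If $Z$ is simply connected, it is not a product of squares.
\end{proposition}

\begin{proof}
If the class were trivial, the mapping torus of $\hat f$ would have a trivialization extending the given one on $K$. We could then choose metrics so that every fiber is isometric, relative to $K$, to the fiber over the corner $(1,1)$ in the previous proof. Proposition~\ref{position}(2) would give $\lambda_1>-1/4$ on all of $\mm$. By Proposition~\ref{position}(1), the map $\lambda/|\lambda|$ would then miss the point $(-1,0)$. The winding number would be zero, contradicting Proposition~\ref{one}.

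Now let $Z$ be simply connected, so that there are no loops $\gamma_i$, and suppose the class is a product of squares. Then the mapping torus is isomorphic, relative to $K$, to the boundary of a bundle over a compact nonorientable surface, whose transition functions are locally constant and equal to the identity on $K$. Transfer the metrics of Proposition~\ref{one} to this boundary, and extend them to admissible metrics over the surface. The proof of Proposition~\ref{one} shows that $\lambda/|\lambda|$ has odd degree on the moduli space over the boundary. But this 1-manifold bounds the perturbed moduli space over the surface, which is compact and on which $\lambda\neq0$. So the degree is even, a contradiction.
\end{proof}

It remains to allow isotopies that move the boundary. We use the following result of Akbulut and Ruberman \cite[Theorem 5.2 and its proof]{AR}. For every closed, connected, oriented 3-manifold $Y$ there is a homology cobordism $Q$ from $Y$ to a hyperbolic manifold such that $\pi_1(Y)$ normally generates $\pi_1(Q)$, and such that $Q\cup Q'\cong Y\times[0,1]$, relative to the boundary, for some cobordism $Q'$.

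Apply this to $Y=M\#M$, set $W=W^{++}\cup Q$, and extend $f$ by the identity. Then $W$ is simply connected and not spin, and $\del W$ is a hyperbolic homology sphere. Part (1) of Theorem~\ref{main} was established in Subsection~\ref{sec:f}. Gluing on $Q'$ and extending by the identity defines a homomorphism
$$\pi_0\diff(W\#Z,\del)\to\pi_0\diff(W^{++}\#Z,\del)$$
which takes $f\#\id$ to $f\#\id$. Hence Proposition~\ref{relative} holds with $W$ in place of $W^{++}$. An element of a group vanishes in $H_1(-;\zz/2)$ exactly when it is a product of squares, so this proves Theorem~\ref{abel}.

Finally, restriction to the boundary gives an exact sequence
$$\pi_1\diff(\del W)\to\pi_0\diff(W\#Z,\del)\to\pi_0\diff(W\#Z).$$
By Gabai's theorem \cite{Ga}, the identity component of the diffeomorphism group of a closed hyperbolic 3-manifold is contractible. The first group is therefore trivial and the second map is injective. This proves part (2) of Theorem~\ref{main}. \qed

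\end{document}
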